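# Torsion in the Cohomology of Local Shimura Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\mathbb Z_\ell$-cohomology of a moduli space of local shtukas is torsion-free for all but finitely many $\ell$. This holds at parahoric level for every quasi-split group, and at every level for general linear, unitary and special orthogonal groups and for $\mathrm{GSp}_4$. As an application, we extend Gabber's torsion-freeness theorem to the supersingular locus of the Siegel modular variety in every genus.

## Notation

1. Let $E/\mathbb Q_p$ be a finite extension with Weil group $W_E$, and let $k$ be an algebraic closure of its residue field. The letter $\ell$ denotes a prime different from $p$. "Almost all" means all but finitely many.
2. Let $G/E$ be a quasi-split connected reductive group, with a fixed maximal split torus and relative Weyl group $W$. Parabolic and Levi subgroups contain the centralizer of this torus. The unipotent radical of $P$ is $U_P$.
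3. Let $X$ be the Fargues–Fontaine curve, $\mathrm{Bun}_H$ the stack of $H$-bundles on it, and $i_b:\mathrm{Bun}_G^b\to\mathrm{Bun}_G$ the stratum of $b\in B(G)$. The $\sigma$-centralizer of $b$ is $G_b$.
4. We write $\mathrm{Div}^n=(\mathrm{Div}^1)^n$. Loop groups are $\mathcal LH\supset\mathcal L^+H$, and $\mathrm{Gr}_H=\mathcal LH/\mathcal L^+H$.
5. A *block* $\mathfrak s$ of $G$ is an element $b\in B(G)$ together with a Bernstein component of complex representations of $G_b(E)$. We write $D(\mathfrak s)$ for its derived category, $\mathcal P_{\mathfrak s}$ for a finitely generated projective generator, and $\mathfrak s^\vee$ for the contragredient block. Objects of $D(\mathfrak s)$ are viewed as sheaves through $i_{b!}$. For a sheaf $Y$ on $\mathrm{Bun}_G$, the $\mathfrak s$-component of $i_b^*Y$ is $Y_{\mathfrak s}$.
6. An $L$-parameter is *elliptic* if it factors through no proper parabolic. A block is *elliptic* if $b$ is basic and its Fargues–Scholze parameters are elliptic. It has *elliptic support* if its supercuspidal support $(M,\pi)$ is such that the parameter of $\pi$ is elliptic for $M$.
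7. An object is *built from* a class of objects if it lies in the smallest full subcategory containing them and closed under shifts and colimits. This subcategory is closed under extensions and retracts.

## 1. Introduction

Let $(G,b,\mu)$ be a local shtuka datum and $K\subset G(E)$ a compact open subgroup. The moduli space $\mathrm{Sht}(G,b,\mu)_K$ of [SW] carries a Satake sheaf $\mathcal S_\mu$ with $\mathbb Z_\ell$-coefficients, and we consider the smooth $G_b(E)$-representations
$$H^i_c(\mathrm{Sht}(G,b,\mu)_{K,\mathbb C_p},\mathcal S_\mu).$$
For minuscule $\mu$ these are, up to a shift, the groups $H^i_c(-,\mathbb Z_\ell)$ of a local Shimura variety, such as the generic fibre of a Rapoport–Zink space. Their torsion measures the difference between the mod $\ell$ theory and the reduction of the $\ell$-adic theory. We ask whether it vanishes for almost all $\ell$.

For a global Shimura variety this follows from the comparison with singular cohomology. Local Shimura varieties have no such comparison, and the question belongs with the corresponding one in characteristic $p$. There Gabber [Ga] proved torsion-freeness for almost all $\ell$ for smooth projective varieties; see [Or] for the smooth proper case. The extension to singular or non-proper varieties is predicted by [MR, Conjecture 6.3] and is open.

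**Definition 1.1.** The group $G$ is *of classical type* if there is a homomorphism $G'\to G$ inducing an isomorphism of adjoint groups, where $G'$ is a product of Weil restrictions of quasi-split groups $\mathrm{SL}_n$, $\mathrm U_n$, $\mathrm{SO}_n$ and $\mathrm{GSp}_4$.

This class contains $\mathrm{GL}_n$ and the unitary similitude groups, and is closed under passing to Levi subgroups. It does not contain symplectic groups of rank at least $3$. We prove the following.

**Theorem 1.2.** *Assume that one of the following holds.*

1. *The group $K$ contains the pro-$p$ radical of an Iwahori subgroup; for example, $K$ is parahoric.*
2. *The group $G$ is of classical type.*

*Then, for almost all $\ell$, the groups $H^i_c(\mathrm{Sht}(G,b,\mu)_{K,\mathbb C_p},\mathcal S_\mu)$ are torsion-free for all $i$.*

There is no condition on $p$, $b$ or $\mu$. The proof gives more: for almost all $\ell$, the cohomology complexes are specializations of a single complex over a finitely generated ring (Theorem 4.5). Combined with uniformization, this gives new cases of the problem in characteristic $p$.

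**Theorem 1.3.** *Let $g\ge1$, let $N\ge3$ be prime to $p$, and let $S\subset\mathcal A_{g,N}\otimes\overline{\mathbb F}_p$ be the supersingular locus. Then $H^*(S,\mathbb Z_\ell)$ is torsion-free for almost all $\ell$.*

**Remark 1.4.**

1. Boyer [Boy] proved that the Lubin–Tate tower has torsion-free cohomology for every $\ell\neq p$. Drinfeld's half-space and its first covering are treated in [SS] and [Wa]. These arguments use the special geometry of those spaces. The torsion results of [CS] and [HL] apply to more groups, but only after localizing at generic parameters. We make no such localization.
2. Scholze [Sch2] used motives to show that Fargues–Scholze parameters are independent of $\ell$, and we use his formalism throughout. The existence of a motive does not by itself bound torsion, as the open problem above shows.
3. Our exceptional set of primes is ineffective and may depend on $K$. For general $G$ and deep level, we treat the blocks with elliptic support unconditionally, and the others only under the hypothesis $(*)$ of Proposition 4.6.
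4. For unitary and orthogonal groups, case (2) uses the endoscopic classification of Arthur and Mok. It inherits the dependence of that work on the twisted weighted fundamental lemma; see [DHKZ, §1.3]. Case (1), the case of $\mathrm{GL}_n$, and Theorem 1.3 do not use it.

Here is the idea of the proof. We take an ultraproduct of the $\ell$-adic realizations and degenerate it to a realization that factors through numerical motives. A motivic Galois group $\Pi$ acts on the numerical realization. If $\Pi$ acts on each Bernstein component of the cohomology through a character, then a form of Nakayama's lemma shows that the degeneration is trivial, and the theorem follows.

To control $\Pi$ we use the Bernstein–Zelevinsky pairing on $\mathrm{Bun}_G$. On elliptic blocks, the spectral action and the compatibility of the pairing with Hecke operators suffice. We then show, by a Bruhat decomposition, that $\Pi$ acts trivially on the pairing of two Eisenstein series induced from suitably normalized elliptic sheaves. This determines the action on their stalks without computing them: if a tensor product of two nonzero representations of $\Pi$ is trivial, then each factor is a multiple of a character. The last step is analogous to the use of $(Y\times Y)/G^F$ in [DL].

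Section 2 constructs the degeneration, and Section 3 contains the geometry of Eisenstein series. We prove Theorem 1.2 in Section 4 and Theorem 1.3 in Section 5.

## 2. Motivic Coefficients

We use the motivic sheaves $D_{\rm mot}$ of [Sch1, Sch2]. They form a six-functor formalism with excision, linear over the category $D_{\rm mot}(k)$ of étale motives over $k$. Base change along the $\ell$-adic realization recovers the categories and Hecke operators of [FS] on $\mathrm{Bun}_G$.

A *coefficient category* is a rigid, compactly generated, $\mathbb C$-linear stable tensor $\infty$-category $\mathcal K$, with a colimit-preserving tensor functor from $D_{\rm mot}(k)$ and a trivialization of the Tate twist. Given $\mathcal K$, put
$$D(Z)=D_{\rm mot}(Z)\otimes_{D_{\rm mot}(k)}\mathcal K,\qquad \mathcal C_G=D(\mathrm{Bun}_G),\qquad \langle Y,Y'\rangle=R\Gamma_c(\mathrm{Bun}_G,Y\otimes Y')\in\mathcal K.$$
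This is the pairing that defines Bernstein–Zelevinsky duality. We need the following results of [Sch2, §§3–6], stated after base change to $\mathcal K$.

**(M1)** We have $D(\mathrm{Bun}_G^b)=D(G_b(E),\mathbb C)\otimes\mathcal K$. A sheaf is compact if and only if its stalks are compact and almost all zero.

**(M2)** We have $D(\mathrm{Div}^1)=\mathcal W\otimes\mathcal K$, where $\mathcal W$ is the $\mathbb C$-linear category of complexes of Weil–Deligne representations. The functor $R\Gamma_c(\mathrm{Div}^1,-)$ is induced by a functor $\mathcal W\to D(\mathbb C)$.

**(M3)** There are Satake sheaves $\mathcal S_V$ for $V\in\mathrm{Rep}({}^LG^n)$, compatible with fusion and mixed Tate along Schubert cells. Exchanging the two bundles preserves the Satake category. Constant terms correspond to restriction to Levi subgroups, up to shifts and twists. A pro-unipotent loop group acting trivially does not change the equivariant category (cf. [FS, Proposition VI.4.1]).

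**(M4)** The Hecke operator $T_V$ maps $\mathcal C_G$ into $\mathcal C_G\otimes\mathcal W^{\otimes n}\subset D(\mathrm{Bun}_G\times\mathrm{Div}^n)$. Forgetting the Weil–Deligne action gives endofunctors $T_V$ for $V\in\mathrm{Rep}(\hat G)$. These preserve compact objects, and $T_{V^\vee}$ is adjoint to $T_V$ on both sides. They extend to a spectral action. Excursion operators act on each block through the Fargues–Scholze map to its Bernstein centre.

The endofunctors $T_V$ and the compactness statements are already available with $\mathbb Z[1/p]$-coefficients in $D_{\rm mot}$. By (M3) and the projection formula, for each $V$ there is $V'$ with
$$\langle T_VY,Y'\rangle\simeq\langle Y,T_{V'}Y'\rangle. \tag{1}$$

Rational motives over $k$ are generated by Chow motives, which have no positive Ext groups between them. Hence a colimit-preserving tensor functor out of rational motives is the same as an additive tensor functor on the full $\infty$-subcategory of Chow motives [Bon, Ao].

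Let $\mathrm{Num}$ be the category of numerical motives over $k$ with complex coefficients. It is semisimple and, after the usual change of signs, Tannakian [Ja, KM]. It is countably generated, so it has a fibre functor $\omega$ over $\mathbb C$, unique up to isomorphism. The functor $M\mapsto\bigoplus_i\omega(h^iM)[-i]$ on Chow motives defines the *numerical realization*
$$\nu:D_{\rm mot}(k)\to D(\mathbb C).$$
By uniqueness of $\omega$, the functor $\nu$ is isomorphic to its complex conjugate.

We compare $\nu$ with two kinds of realization $r:D_{\rm mot}(k)\to D(\mathcal O)$.

* The $\ell$-adic realization, with $\mathcal O=\overline{\mathbb Q}_\ell\simeq\mathbb C$.
* The ultraproduct realization for a non-principal ultrafilter $\mathcal U$ on the primes (cf. [BS, Or]), with $\mathcal O=\prod_{\mathcal U}\overline{\mathbb Z}_\ell$.

In the second case, $\mathcal O$ is a strictly henselian valuation ring whose residue field is isomorphic to $\mathbb C$. We fix a coefficient field $\mathbb C\subset\mathcal O$. The integral $\ell$-adic realizations define a tensor functor from compact motives to $\prod_{\mathcal U}\mathrm{Perf}(\overline{\mathbb Z}_\ell)$. This category is $\mathbb Q$-linear and contains $\mathrm{Perf}(\mathcal O)$ as a full subcategory. By the theorems of Deligne and Gabber, a smooth projective variety is sent to a finite sum of shifts of $\mathcal O$. So the functor lands in $\mathrm{Perf}(\mathcal O)$, and $r$ is its extension by colimits.

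**Proposition 2.1.** *For each such $r$ there exist:*

* *a connected pro-reductive group $\Pi$ over $\mathbb C$ whose character group is a $\mathbb Q$-vector space;*
* *a commutative algebra $\Gamma$ with $\Pi$-action such that $\Gamma^\Pi=\mathbb C$;*
* *a $\Pi$-invariant point $0:\Gamma\to\mathbb C$ and a point $x:\Gamma\to\mathcal O$;*
* *a structure of coefficient category on $\mathcal K_\Gamma=\mathrm{Mod}_\Gamma(D(\mathrm{Rep}\,\Pi))$,*

*such that the fibres at $0$ and $x$ give $\nu$ and $r$, respectively.*

*Proof.* We first show that on Chow motives $r$ is isomorphic, as a tensor functor, to $M\mapsto\bigoplus H^i(rM)[-i]$. This is the argument that purity implies formality (cf. [CH]).

Compact motives descend to finite fields, so Frobenius lifts $r$ to $\mathrm{colim}_n\mathrm{Fun}(B(n\mathbb Z),\mathrm{Perf}(\mathcal O))$. Call an object of this category pure if each $H^i$ is free and is killed by a rational polynomial in Frobenius whose roots have weight $i$. Chow motives have pure realizations. For pure $C,C'$ and $j\ne0$, the operator $\mathrm{Frob}-1$ is invertible on $\mathrm{Ext}^j_{\mathcal O}(C,C')$, because $\mathbb Q\subset\mathcal O$. Thus mapping spaces between pure objects are discrete. The tensor category of pure objects is therefore equivalent to that of pure graded modules, viewed as complexes with zero differential. This proves the claim.

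Let $\mathrm{Mot}_r$ be the idempotent complete category of pure motives with complex coefficients, modulo homological equivalence for $r$. The Künneth projectors are polynomials in Frobenius, so we may change signs in the symmetry. After this change, every object is killed by an exterior power. By André–Kahn and O'Sullivan [AK, OS], the projection $\mathrm{Mot}_r\to\mathrm{Num}$ then has an essentially surjective symmetric monoidal section $s$.

Put $\Pi_0=\mathrm{Aut}^\otimes(\omega)$ and
$$\Gamma=\bigoplus_{\tau\in\mathrm{Irr}(\Pi_0)}\mathrm{Hom}(s\tau,\mathbf 1)\otimes\tau .$$
This is a commutative $\Pi_0$-algebra with invariants $\mathbb C$, and $\mathrm{Mot}_r$ is the category of equivariant modules $\tau\otimes\Gamma$ with $\tau$ finite-dimensional. The projection to $\mathrm{Num}$ is the fibre at an invariant point $0$.

The fibre functor $H^*r\circ s$ is isomorphic to $\omega\otimes\mathcal O$. Indeed, the scheme of isomorphisms is a countable inverse limit of smooth surjections over the strictly henselian ring $\mathcal O$. So $H^*r$ is the fibre at a point $x$. Since $H^*r$ is faithful on $\mathrm{Mot}_r$, the orbit map of $x$ embeds $\Gamma$ in $\mathcal O\otimes\mathbb C[\Pi_0]$. In particular $\Gamma$ is reduced.

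Let $f\in\Gamma$ be invariant under $\Pi_0^\circ$, with $f(0)=0$. It has finitely many $\Pi_0$-translates. Their elementary symmetric functions are invariant and vanish at $0$, so they vanish. Hence $f$ is nilpotent, and $f=0$. This shows $\Gamma^{\Pi_0^\circ}=\mathbb C$.

Let $\Pi_1$ be the identity component of the kernel of the Tate character. The group $\Pi_0^\circ$ is generated by $\Pi_1$ and the weight cocharacter. The latter acts trivially on $\Gamma$, since morphisms preserve Künneth degrees. Thus $\Gamma^{\Pi_1}=\mathbb C$. Finally, let $\Pi$ be the pullback of $\Pi_1\to\Pi_1^{\rm ab}$ to the pro-torus with character group $X^*(\Pi_1)\otimes\mathbb Q$. Sending a Chow motive $M$ to $\bigoplus_i h^i(M)[-i]$, regarded as a complex of $\Gamma$-modules, defines the required functor to $\mathcal K_\Gamma$. ∎

Put $\mathcal K_0=D(\mathrm{Rep}\,\Pi)$. This is a coefficient category through the fibre at $0$. For a $\mathbb C$-linear category $\mathcal D$, every object of $\mathcal D\otimes\mathcal K_0$ is the sum of its isotypic parts. We call it *constant* if only the trivial representation occurs.

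**Lemma 2.2.** *Let $Y\in D(\mathfrak s)\otimes\mathcal K_\Gamma$ be compact. If its fibre at $0$ is $Y_0\otimes\chi$, with $Y_0\in D(\mathfrak s)$ and $\chi$ a character of $\Pi$, then $Y\simeq Y_0\otimes\chi\otimes\Gamma$.*

*Proof.* We may assume $\chi=1$. By compactness, $Y$ is built from objects $\rho\otimes\tau\otimes\Gamma$, with $\tau$ in a finite set of irreducible representations containing $1$. So we may regard $Y$ as a module in $D(\mathfrak s)$ over the algebra $\mathsf B=\mathrm{End}(\bigoplus_\tau\tau\otimes\Gamma)$.

Let $\mathsf J$ be the kernel of evaluation at $0$, so that $\mathsf B/\mathsf J=\prod_\tau\mathbb C$. Write $S_\tau$ for the simple modules. The characteristic polynomial of an element of $\mathsf J$ has coefficients in $\Gamma^\Pi=\mathbb C$, so it can be computed at $0$. Hence $\mathsf J$ is nil of bounded exponent, and it is nilpotent by the Nagata–Higman theorem.

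By assumption, $Y\otimes_{\mathsf B}S_\tau=0$ for $\tau\ne1$. Let $e$ be the idempotent of $\tau=1$. Since $e\mathsf Be=\mathbb C$, the module $\mathsf Je$ has a finite filtration by sums of modules $S_\tau$ with $\tau\ne1$. Therefore $Ye=Y\otimes_{\mathsf B}S_1=Y_0$. The cone of $Ye\otimes e\mathsf B\to Y$ is killed by tensoring with every $S_\tau$, so it is zero. ∎

## 3. Eisenstein Series

In this section $\mathcal K$ is any coefficient category. For a parabolic $P$ with Levi $M$, consider
$$\mathrm{Bun}_M\xleftarrow{\ \mathfrak q\ }\mathrm{Bun}_P\xrightarrow{\ \mathfrak p\ }\mathrm{Bun}_G .$$
We use the unnormalized versions $\mathrm{Eis}_P=\mathfrak p_!\mathfrak q^*$ and $\mathrm{CT}_P=\mathfrak q_!\mathfrak p^*$ of the functors of [HHS]. They are transitive in $P$, and $\langle\mathrm{Eis}_PA,Y\rangle=\langle A,\mathrm{CT}_PY\rangle$.

**Lemma 3.1.** *Let $H=L\ltimes N$ with $L$ reductive and $N$ unipotent. Let $N_0\subset N$ have a filtration by normal subgroups of $H$ whose graded pieces are vector groups on which $H$ acts linearly through $L$. Let $f:\mathrm{Bun}_H\to\mathrm{Bun}_{H/N_0}$. Then $f_!\mathbf 1$ is the pullback of an invertible sheaf $\mathcal I$ on $\mathrm{Bun}_L$, whose restriction to each stratum is a shift of an unramified character.*

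*Proof.* We may assume that $N_0$ is a vector group, with associated vector bundle $\mathcal V$. Then $f$ is a torsor under the Picard stack $R\Gamma(X,\mathcal V)[1]$, which is pulled back from $\mathrm{Bun}_L$ and is cohomologically smooth [Sch2, §2]. By translation invariance, $f^!\mathbf 1$ is the pullback of the dualizing complex of this Picard stack along its zero section.

The geometric fibres are obtained from discs, affine lines and $\underline E$ by extensions and quotients, and have trivial homology. Thus $f_!f^!\mathbf 1=\mathbf 1$, and $f_!\mathbf 1$ is pulled back from an invertible sheaf $\mathcal I$ whose geometric stalks are shifted Tate twists. The character of $\mathcal I$ on a stratum can be read off in an $\ell$-adic realization. It is unramified by [HI, Theorem 1.5], applied to the parabolic of $\mathrm{GL}_{d+1}$ with Levi $\mathrm{GL}_d\times\mathrm{GL}_1$, where $d$ is the rank of $\mathcal V$. ∎

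**Lemma 3.2.** *Let $\mathfrak s$ be a block of $G$.*

1. *There are a parabolic $P$ with Levi $M$ and a basic supercuspidal block $\mathfrak t$ of $M$ such that we may take $\mathcal P_{\mathfrak s}=\mathrm{Eis}_P\mathcal P_{\mathfrak t}$. Here $P\ne G$ unless $\mathfrak s$ is basic and supercuspidal, and $\mathfrak t$ is elliptic if $\mathfrak s$ has elliptic support.*
2. *There is a conservative functor $F:D(\mathfrak s)\to D(\mathbb C)$ such that $\langle\mathcal P_{\mathfrak s^\vee},Y\rangle=(F\otimes\mathrm{id})(Y_{\mathfrak s})$.*

*Proof.* The Levi subgroup of $G_b$ supporting $\mathfrak s$ is $M_{b_M}$, for a Levi $M\subset G$ and a basic reduction $b_M$ of $b$. Choose $P$ so that the bundle associated with $b_M$ and $\mathrm{Lie}\,U_P$ has non-negative slopes. Then there is only one $P$-bundle over $b_M$, and $\mathrm{Eis}_P$ on this stratum is parabolic induction to $G_b(E)$ followed by $i_{b!}$. Parabolic induction of a supercuspidal progenerator is a progenerator, by Bernstein. This proves (1).

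Apply Lemma 3.1 to the Harder–Narasimhan parabolic of $b$. It shows that $R\Gamma_c(\mathrm{Bun}_G^b,-)$ is $G_b(E)$-homology, up to a shift and an unramified twist. This proves (2). ∎

The first part of the next lemma is the standard filtration of [BG]; see [Ham] for the principal case on the Fargues–Fontaine curve.

**Lemma 3.3.**

1. *The sheaf $T_V\mathrm{Eis}_PA$ has a finite filtration whose graded pieces are, up to shifts and twists, the sheaves $\mathrm{Eis}_PT_{V_j}A$. Here the $V_j$ are the graded pieces of $V|_{{}^LM^n}$ for the central cocharacter dual to $\det\mathrm{Lie}\,U_P$.*
2. *The sum $\mathcal C_G^{\rm ell}$ of the categories $D(\mathfrak s)\otimes\mathcal K$ over the elliptic blocks is a Hecke-stable direct factor of $\mathcal C_G$. It is killed by $\mathrm{CT}_P$ for $P\ne G$.*

*Proof.* The sheaf in (1) is a pushforward from the stack of $P$-bundles together with a modification of the induced $G$-bundle. The stratification of $\mathrm{Gr}_G$ by the components of $\mathrm{Gr}_P$ cuts this stack into stacks of modifications of $P$-bundles. On each piece, push forward first along $\mathrm{Gr}_P\to\mathrm{Gr}_M$. This replaces $\mathcal S_V$ by its constant term, and (1) follows from (M3) and base change.

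The elliptic parameters form an open and closed substack [FS, §X.2]. The corresponding factor for the spectral action is $\mathcal C_G^{\rm ell}$, by (M4) and the compatibility of parameters with strata and parabolic induction [FS, §IX.7]. Elliptic blocks are supercuspidal, and they are stable under contragredients [FS, §IX.5].

The filtration in (1) is natural in $V$ and compatible with fusion and with the Weil group actions. An excursion operator on $\mathrm{Eis}_PA$ is therefore a filtered endomorphism of an object with only one graded piece. So it is induced by an excursion operator on $A$, for the embedding ${}^LM\to{}^LG$ twisted by an unramified central cocycle. It follows that $\mathrm{Eis}_PA$ has no elliptic component when $P\ne G$, first for compact $A$ and then for all $A$. For $Y\in\mathcal C_G^{\rm ell}$ we get $\langle A,\mathrm{CT}_PY\rangle=0$ for all $A$. By Lemma 3.2(2), $\mathrm{CT}_PY=0$. ∎

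We next need a local computation. Let $Q_1,Q_2$ be parabolics with the same Levi $L$. Let $\lambda$ be a central cocharacter of $L$ whose attracting parabolic is $Q_1$, and put $O_\lambda=\mathcal L^+U_{Q_1}\cdot t^\lambda\subset\mathrm{Gr}_G$.

**Lemma 3.4.** *Let $\mathcal F\in D(\mathcal L^+L\backslash\mathrm{Gr}_L)$ be the $!$-pushforward of the constant sheaf along $O_\lambda\times_{\mathrm{Gr}_G}\mathrm{Gr}_{Q_2}\to\mathrm{Gr}_L$. Then $\mathcal F$ is built from sheaves $\mathcal S_V\otimes\mathbb L$ with $\mathbb L\in\mathcal W$.*

*Proof.* The sheaf $\mathcal F$ is a retract of the pushforward of its pullback to a finite étale cover of $\mathrm{Div}^1$. So we may assume that $G$ is split. Call a sheaf on $\mathrm{Div}^1$ *cellular* if it is a finite extension of shifts of unramified characters in $\mathcal W$. We first show that the restriction of $\mathcal F$ to each section $t^\eta$ is cellular, using Deodhar's recursion [De].

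Let $I$ be the Iwahori subgroup of a Borel contained in $Q_1$. Put $I_L=I\cap\mathcal L^+L$ and $J=I_L\cdot\mathcal LU_{Q_2}$. The $I$-orbits $C_w$ and the $J$-orbits $S_y$ in the affine flag variety are indexed by the extended affine Weyl group. We claim that $R\Gamma_c(C_w\cap S_y)$, taken relative to $\mathrm{Div}^1$, is cellular. This is clear if $w$ has length zero.

Suppose $ws>w$ for a simple reflection $s$, and consider the $\mathbb P^1$-fibration attached to $s$. Label $\{y,ys\}=\{y_0,y_1\}$ so that $S_{y_0}$ meets fibres in a point and $S_{y_1}$ meets them in an affine line. Then:

* $C_{ws}\cap S_{y_0}$ is isomorphic to $C_w\cap S_{y_1}$;
* $C_{ws}\cap S_{y_1}$ is the union of an $\mathbb A^1$-bundle over $C_w\cap S_{y_0}$ and a $\mathbb G_m$-bundle over $C_w\cap S_{y_1}$.

The claim follows by induction. Since $O_\lambda$ is an $I$-orbit, $R\Gamma_c(O_\lambda\cap Jt^\eta)$ is cellular. This is the cohomology of $\mathcal F$ on the affine space $I_Lt^\eta$, along which $\mathcal F$ is constant. So the restriction of $\mathcal F$ to $t^\eta$ is cellular.

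A Schubert cell in $\mathcal L^+L\backslash\mathrm{Gr}_L$ is, up to a pro-unipotent group, the classifying stack of a split connected reductive group over $\mathrm{Div}^1$. Sheaves on it are modules over the homology of that group, which is a connective algebra in $\mathcal W$ with $H_0=\mathbb C$. By truncation, the restriction of $\mathcal F$ to each cell is a finite extension of pullbacks from $\mathcal W$. The same holds for the sheaves $\mathcal S_V$, and for irreducible $V$ the sheaf $\mathcal S_V$ is invertible on its open cell. As $\mathcal F$ has bounded support, the lemma follows by induction on the support. ∎

We now study one Bruhat stratum in the pairing of two Eisenstein series, in the manner of the geometric lemma of [BZ]. Let $P_1,P_2$ be parabolics with Levis $M_1,M_2$, and put
$$L=M_1\cap M_2,\qquad R_1=M_1\cap P_2,\qquad R_2=M_2\cap P_1.$$
Thus $R_i$ is a parabolic of $M_i$ with Levi $L$. Let $Z(P_1,P_2)\subset\mathrm{Bun}_{P_1}\times_{\mathrm{Bun}_G}\mathrm{Bun}_{P_2}$ be the locus where, on each geometric fibre of the curve, the two reductions are generically in the relative position $P_1P_2$. It is locally closed, because the vanishing of a section of a vector bundle on $X_S$ is a closed condition on $S$.

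**Proposition 3.5.** *Let $A_i\in\mathcal C_{M_i}$ and $C=R\Gamma_c(Z(P_1,P_2),A_1\boxtimes A_2)$.*

1. *If $\mathrm{CT}_{R_1}A_1=0$, then $C=0$.*
2. *If $M_2=L$, then $C$ is built from objects $\langle A_1,\mathrm{Eis}_{R_1}A'\rangle$, where*
$$A'=\mathrm{pr}_!\big(T_{V'}(\mathcal I\otimes T_VA_2)\otimes\mathbb L\big).$$
*Here $n\geq 0$, $V,V'\in\mathrm{Rep}({}^LL^n)$, $\mathbb L\in\mathcal W^{\otimes n}$, the sheaf $\mathcal I$ is as in Lemma 3.1, both Hecke operators have the same legs, and $\mathrm{pr}:\mathrm{Bun}_L\times\mathrm{Div}^n\to\mathrm{Bun}_L$ is the projection.*

*Proof.* We use repeatedly that $R\Gamma_c$ is built from the cohomology of the strata of a locally finite stratification.

*Step 1: reduction to a common Levi.* Put $Q_i=R_iU_{P_i}$. These parabolics have Levi $L$, and $H:=P_1\cap P_2$ equals $Q_1\cap Q_2$. We claim that $Z(Q_1,Q_2)\to Z(P_1,P_2)$ is the disjoint union of the strata of such a stratification.

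Choose a representation $\mathsf V$ of $G$ with a line $Ev$ whose stabilizer is $P_2$. Choose a central cocharacter of $M_1$ with attracting parabolic $P_1$. Let $\mathsf V^{\ge}\supset\mathsf V^{>}$ be the sums of the weight spaces whose weights are at least, respectively greater than, the weight of $v$. On $Z(P_1,P_2)$, the second reduction is a line subbundle of the bundle associated with $\mathsf V^\ge$. Its projection to the bundle associated with $\mathsf V^\ge/\mathsf V^>$ is nonzero on every geometric fibre. This projection defines a generic reduction of the $M_1$-bundle to $R_1$.

The spaces of effective divisors of fixed degree on $X$ are proper. So the degree of the divisor of zeros of the projection is upper semicontinuous. Where this degree is constant, the divisor exists in families, since a proper map that is bijective on geometric points is an isomorphism. On that locus the generic reduction extends to a reduction. Repeating the argument with the indices exchanged proves the claim.

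*Step 2: a canonical modification.* Make the same choices for $(Q_1,Q_2)$, and call the cocharacter $\lambda$. The closure of the orbit $O=Q_1/H\subset G/Q_2$ lies in $\mathbb P(Ev\oplus\mathsf V^>)$. Let $\phi$ be the coordinate along $v$. Then $O$ is the locus $\phi\ne0$ in its closure, because $O$ is the attracting set of $[v]$ under $\lambda$.

On $Z(Q_1,Q_2)$, the coordinate $\phi$ gives a section of a line bundle on the curve, nonzero on every fibre. Its divisor $\mathsf D$ is the locus where the relative position degenerates. Stratify by the multiplicities of $\mathsf D$, and pass to the finite étale cover $Z_m$ on which
$$\mathsf D=\sum_{i=1}^n m_ix_i,\qquad (x_i)\in\mathrm{Conf}\subset\mathrm{Div}^n,$$
where $\mathrm{Conf}$ is the locus of distinct points. The cohomology of a stratum is a retract of that of $Z_m$, so it suffices to treat $Z_m$.

Let $\mathcal G$ be the universal $Q_1$-bundle. At $x_i$, choose a local equation $\xi$ and a frame $\epsilon$ of $\mathcal G$ over the completed local ring. Let $\mathcal G'$ be the modification of $\mathcal G$ with frame $\epsilon\lambda(\xi)^{-m_i}$ at each $x_i$. It does not depend on the choices, because conjugation by $\lambda(\xi)$ maps $\mathcal L^+Q_1$ into itself.

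In the frame $\epsilon$, the affine coordinates of the $Q_2$-reduction on the chart $\phi\ne0$ have poles of order at most $m_i$. Passing to the new frame multiplies each coordinate by $\xi^{jm_i}$ for some $j\ge1$. Hence the reduction lies in $O$ everywhere on $\mathcal G'$. In other words, $\mathcal G'$ is an $H$-bundle.

Conversely, $\mathcal G$ is recovered from $\mathcal G'$ by giving, at each $x_i$, a point of $O_{m_i\lambda}\times_{\mathrm{Gr}_G}\mathrm{Gr}_{Q_2}$. Let $\psi$ be the character of $Q_2$ on $v$. If this point is represented by $q\in\mathcal LQ_2$, then the order of $\phi$ at $x_i$ is $\mathrm{ord}\,\psi(q)-m_i\langle\psi,\lambda\rangle$. So the condition that the order equals $m_i$ defines the preimage $Y_i$ of a union of components of $\mathrm{Gr}_L$. With $Y=\prod_iY_i$, Beauville–Laszlo gluing gives
$$Z_m\simeq(\mathrm{Bun}_H\times\mathrm{Conf})\times^{\mathcal L^+H}Y .$$
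Here and below, loop groups and Grassmannians are products over the points $x_i$.

*Step 3: integration.* Put $\bar H=H/(U_{P_1}\cap U_{P_2})=R_1\times_LR_2$, and let $\Omega=\prod_i\mathcal L^+U_{R_1}t^{m_i\lambda}\subset\mathrm{Gr}_{R_1}$. The sheaf $A_1\boxtimes A_2$ is pulled back along the composite
$$Z_m\to(\mathrm{Bun}_H\times\mathrm{Conf})\times^{\mathcal L^+H}(\Omega\times\mathrm{Gr}_{R_2})\to(\mathrm{Bun}_{\bar H}\times\mathrm{Conf})\times^{\mathcal L^+\bar H}(\Omega\times\mathrm{Gr}_{R_2}).$$

The pushforward of $\mathbf 1$ along the first map comes from an $\mathcal L^+H$-equivariant sheaf on $\Omega\times\mathrm{Gr}_{R_2}$. The kernel of $\mathcal L^+H\to\mathcal L^+R_2$ acts trivially on $\mathrm{Gr}_{R_2}$, and it acts transitively on $\Omega$ with pro-unipotent stabilizers. By (M3), this sheaf is the pullback of a sheaf $\mathcal F$ on $\mathcal L^+R_2\backslash\mathrm{Gr}_{R_2}$. The second map is a base change of $\mathrm{Bun}_H\to\mathrm{Bun}_{\bar H}$. By Lemma 3.1, applied to the filtration by $\lambda$-weights, it contributes a factor $\mathcal I$.

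Put $\mathcal Y=(\mathrm{Bun}_{R_2}\times\mathrm{Conf})\times^{\mathcal L^+R_2}\mathrm{Gr}_{R_2}$. Let $\delta:\mathcal Y\to\mathrm{Bun}_L$ record the $L$-bundle of $\mathcal G'$ modified by the central cocharacters $m_i\lambda$ at the points $x_i$. The $R_1$-bundle of $\mathcal G$ determines that of $\mathcal G'$, by the canonical modification of Step 2. So the target of the composite above is $\mathrm{Bun}_{R_1}\times_{\mathrm{Bun}_L,\delta}\mathcal Y$. By base change,
$$R\Gamma_c(Z_m,A_1\boxtimes A_2)=R\Gamma_c\big(\mathcal Y,\ \delta^*\mathrm{CT}_{R_1}(A_1)\otimes\mathcal I\otimes\mathcal F\otimes A_2\big), \tag{2}$$
where $A_2$ is evaluated on the modified $M_2$-bundle. This proves (1).

*Step 4: the case $M_2=L$.* Now $\mathcal Y$ is the Hecke stack of $L$ over $\mathrm{Conf}$. Since $\Omega$ is an affine space, $\mathcal F$ is, up to a shift and twist, an exterior product of summands of the sheaves in Lemma 3.4. So we may replace $\mathcal F$ by $\mathcal S_V\otimes\mathbb L$. The central modification defining $\delta$ is an automorphism of $\mathrm{Bun}_L\times\mathrm{Div}^n$, and pushforward along it is the Hecke operator of a character $V'$.

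The resulting integrand is defined over all of $\mathrm{Div}^n$. The extension by zero of the constant sheaf on $\mathrm{Conf}$ is built from the constant sheaves on partial diagonals. By fusion, restricting the integrand to such a diagonal gives one of the same form with fewer legs. Thus (2) is built from objects $\langle\mathrm{CT}_{R_1}A_1,A'\rangle=\langle A_1,\mathrm{Eis}_{R_1}A'\rangle$ with $A'$ as stated. ∎

## 4. Proof of the Main Theorem

Fix a realization $r$ as in Section 2, and take $\mathcal K=\mathcal K_0=D(\mathrm{Rep}\,\Pi)$.

For a Levi $M$, let $\mathcal R_M$ be the local system on $\mathrm{Bun}_M$ pulled back from $\mathrm{Bun}_{M^{\rm ab}}$ and defined by the regular representation of $M^{\rm ab}(E)$ modulo its maximal compact subgroup. Tensoring with $\mathcal R_M$ commutes with the endofunctors $T_V$. Indeed, on each component of the Hecke stack, the two pullbacks of $\mathcal R_M$ differ only by a twist of the Weil group action.

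**Lemma 4.1.** *If $\mathfrak s$ is a basic supercuspidal block of $M$ and $\rho\in D(\mathfrak s)$ is nonzero, then every object of $D(\mathfrak s)$ is built from $\rho\otimes\mathcal R_M$.*

*Proof.* Let $M^0\subset M_b(E)$ be the subgroup generated by the compact subgroups. Then $\rho\otimes\mathcal R_M$ is a sum of copies of the compact induction of $\rho|_{M^0}$. This restriction is a sum of shifts of irreducible compact representations. The compact induction of any one of them is a projective generator of $\mathfrak s$ [Ber]. ∎

**Proposition 4.2.** *One can attach a character $\chi_{\mathfrak s}$ of $\Pi$ to each elliptic block of each Levi $M\subset G$ so that:*

1. *the category $\mathcal C_M^\circ=\bigoplus_{\mathfrak s\ \rm elliptic}D(\mathfrak s)\otimes\chi_{\mathfrak s}$ is stable under Hecke operators;*
2. *$\chi_{\mathfrak s^\vee}=\chi_{\mathfrak s}^{-1}$, and $\chi_{w\mathfrak s}=\chi_{\mathfrak s}$ for $w\in W$.*

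*Proof.* On $\mathcal C_M^{\rm ell}$, each $T_V$ is a sum of functors $F\otimes\tau$, where $F:D(\mathfrak s)\to D(\mathfrak s')$ preserves colimits and $\tau\in\mathrm{Irr}(\Pi)$. Let $\Sigma(\mathfrak s,\mathfrak s')$ be the set of $\tau$ for which $F\ne0$ for some $V$.

By adjunction, $\Sigma(\mathfrak s',\mathfrak s)=\Sigma(\mathfrak s,\mathfrak s')^\vee$. By Lemma 4.1, the image of a nonzero $F$ generates $D(\mathfrak s')$, so a composite of nonzero such functors is nonzero. Consequently, if $\tau\in\Sigma(\mathfrak s,\mathfrak s')$ and $\tau'\in\Sigma(\mathfrak s',\mathfrak s'')$, then every constituent of $\tau\otimes\tau'$ lies in $\Sigma(\mathfrak s,\mathfrak s'')$.

We claim that $\Sigma(\mathfrak s,\mathfrak s)$ is finite. Only representations $V$ trivial on $Z(\hat M)^{W_E}$ contribute, since the other irreducible ones change the connected component of $\mathrm{Bun}_M$. Let $\varphi$ be a parameter of $\mathfrak s$. Its component in the stack of parameters is the quotient of an affine scheme by $\hat M$. All orbits are closed, with stabilizer conjugate to $S_\varphi$, and $S_\varphi/Z(\hat M)^{W_E}$ is finite [FS, §X.2].

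Choose $V_0\in\mathrm{Rep}(\hat M)$ containing every irreducible representation of this finite group. On this component, the vector bundle of any such $V$ is a quotient of that of some $V_0^{\oplus d}$. It is then a summand, since $\hat M$ is reductive. By the spectral action, every element of $\Sigma(\mathfrak s,\mathfrak s)$ occurs in the compact object $T_{V_0}\mathcal P_{\mathfrak s}$. This proves the claim.

A finite set of irreducible representations of a connected group that is closed under duals and constituents of tensor products contains only the trivial one. So $\Sigma(\mathfrak s,\mathfrak s)=\{1\}$. For $\tau,\tau'\in\Sigma(\mathfrak s,\mathfrak s')$, the group $\Pi$ therefore acts trivially on $\tau\otimes\tau'^\vee$. Hence $\Sigma(\mathfrak s,\mathfrak s')$ is empty or consists of one character $\tau(\mathfrak s,\mathfrak s')$. These characters are multiplicative, so there is a function $\chi$ with
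$$\tau(\mathfrak s,\mathfrak s')=\chi_{\mathfrak s'}\chi_{\mathfrak s}^{-1}. \tag{3}$$
This equation is equivalent to assertion (1).

Apply the duality (1) of Section 2 to $\mathcal P_{\mathfrak s}$ and $\mathcal P_{\mathfrak s'^\vee}$. With Lemma 3.2(2), it gives $\tau(\mathfrak s'^\vee,\mathfrak s^\vee)=\tau(\mathfrak s,\mathfrak s')$. So $\mathfrak s\mapsto\chi_{\mathfrak s^\vee}^{-1}$ also solves (3). Taking all Levis together, the finite group $W\times\mathbb Z/2$ acts on the set of solutions. This set is an affine space over $\mathbb Q$, so the action has a fixed point. ∎

Let $\mathcal E_M\subset\mathcal C_M$ consist of the objects built from $\mathrm{Eis}_R(\mathcal C_L^\circ)$, where $R$ runs over the parabolics of $M$, including $M$, and $L$ is the Levi of $R$. Note that we do not allow tensoring with representations of $\Pi$.

These categories are preserved by Eisenstein functors, and by Hecke operators thanks to Lemma 3.3. By the projection formula, $\mathcal E_M$ is also preserved by tensoring with $\mathcal R_M$.

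**Corollary 4.3.** *Let $Q$ be a parabolic with Levi $M'$, let $B\in\mathcal C_{M'}$, and let $Y\in\mathcal E_G$. Then $\langle\mathrm{Eis}_QB,Y\rangle$ is built from the objects $\langle B,Y'\rangle$ with $Y'\in\mathcal E_{M'}$.*

*Proof.* We may assume $Y=\mathrm{Eis}_PA$ with $A\in\mathcal C_M^\circ$. The pairing is the cohomology of $B\boxtimes A$ on $\mathrm{Bun}_Q\times_{\mathrm{Bun}_G}\mathrm{Bun}_P$. Stratify this stack by generic relative position. The curve remains connected after finite extensions of $E$, so only Galois-stable double cosets occur. These have representatives in $W$. Conjugating $(P,A)$ and using Proposition 4.2(2), we reduce to the stratum $Z(Q,P)$.

If $M\cap M'\ne M$, then $\mathrm{CT}_{M\cap Q}A=0$ by Lemma 3.3(2). The contribution vanishes by Proposition 3.5(1), applied with $A_1=A$.

Otherwise, apply Proposition 3.5(2) with $A_1=B$ and $A_2=A$. The category $\mathcal C_M^\circ$ is a direct factor of $\mathcal C_M$ that is stable under the endofunctors $T_V$ and under unramified twists. Hence $T_{V'}(\mathcal I\otimes T_VA)\otimes\mathbb L$ lies in $\mathcal C_M^\circ\otimes\mathcal W^{\otimes n}$. By (M2), $A'\in\mathcal C_M^\circ$, and so $\mathrm{Eis}_{M'\cap P}A'\in\mathcal E_{M'}$. ∎

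Let $\mathfrak B_G$ be the set of blocks $\mathfrak s$ such that $Y_{\mathfrak s}\ne0$ for some $Y\in\mathcal E_G$. Equivalently, $(\mathrm{Eis}_P\mathcal P_{\mathfrak t})_{\mathfrak s}\ne0$ for some $P$ and some elliptic $\mathfrak t$. By Lemma 3.2(1), it contains all blocks with elliptic support.

This nonvanishing can be tested after forgetting the action of $\Pi$, that is, in the realization $\nu$. So $\mathfrak B_G$ does not depend on $r$. Complex conjugation sends each block to its contragredient, because supercuspidal supports can be twisted to be unitary. It preserves $\nu$ and the Eisenstein functors. Therefore
$$\mathfrak s\in\mathfrak B_G\iff\mathfrak s^\vee\in\mathfrak B_G. \tag{4}$$

**Proposition 4.4.** *The pairing of any two objects of $\mathcal E_G$ is constant. There are characters $\chi_{\mathfrak s}$ of $\Pi$, for $\mathfrak s\in\mathfrak B_G$, such that*
$$\mathcal E_G=\{Y\ :\ Y_{\mathfrak s}\in D(\mathfrak s)\otimes\chi_{\mathfrak s}\text{ for }\mathfrak s\in\mathfrak B_G,\ \ Y_{\mathfrak s}=0\text{ for }\mathfrak s\notin\mathfrak B_G\}.$$

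*Proof.* By induction, assume the result for proper Levi subgroups. The first assertion follows from Corollary 4.3 when one of the two generators is induced from a proper parabolic. When both lie in $\mathcal C_G^\circ$, it follows from Proposition 4.2(2).

Call $\mathfrak s\in\mathfrak B_G$ *good* if $\mathcal P_{\mathfrak s}\otimes\tau_{\mathfrak s}\in\mathcal E_G$ for some irreducible $\tau_{\mathfrak s}$. Suppose that $\mathfrak s$ and $\mathfrak s^\vee$ are good. By the first assertion and Lemma 3.2(2), $Y_{\mathfrak s}\otimes\tau_{\mathfrak s^\vee}$ is constant for every $Y\in\mathcal E_G$. It follows that $\tau_{\mathfrak s}$ is a character $\chi_{\mathfrak s}$, that $Y_{\mathfrak s}\in D(\mathfrak s)\otimes\chi_{\mathfrak s}$ for all $Y\in\mathcal E_G$, and that $D(\mathfrak s)\otimes\chi_{\mathfrak s}\subset\mathcal E_G$. Every sheaf is built from its components $Y_{\mathfrak s}$, by excision on quasi-compact opens. So it suffices to show that all blocks of $\mathfrak B_G$ are good.

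First let $\mathfrak s\in\mathfrak B_G$ be non-basic or non-supercuspidal. Write $\mathcal P_{\mathfrak s}=\mathrm{Eis}_P\mathcal P_{\mathfrak t}$ with $P$ proper and Levi $M$. By (4), $\mathcal P_{\mathfrak s}$ pairs non-trivially with $\mathcal E_G$. By Corollary 4.3, $\mathcal P_{\mathfrak t}$ pairs non-trivially with $\mathcal E_M$. Hence $\mathfrak t\in\mathfrak B_M$, again by (4). By induction $\mathcal P_{\mathfrak t}\otimes\chi_{\mathfrak t}\in\mathcal E_M$, so $\mathfrak s$ is good.

Now let $\mathfrak s\in\mathfrak B_G$ be basic and supercuspidal. Choose $Y\in\mathcal E_G$ with $Y_{\mathfrak s}\ne0$. By the previous case, all non-basic components of $Y$ lie in $\mathcal E_G$. So does the extension by zero of the restriction of $Y$ to the basic locus. This extension has a summand $\rho\otimes\tau$ with $0\ne\rho\in D(\mathfrak s)$ and $\tau$ irreducible. Tensoring with $\mathcal R_G$ and applying Lemma 4.1, we get $\mathcal P_{\mathfrak s}\otimes\tau\in\mathcal E_G$. ∎

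We can now return to integral coefficients. Let $b,b'\in B(G)$ and let $\mu$ be a dominant cocharacter. Let $\rho$ be a compact object of $D(G_{b'}(E),\mathbb Z[1/N])$, where $p\mid N$. For $\ell\nmid N$, put
$$C_\ell=i_b^*T_\mu i_{b'!}(\rho\otimes\mathbb Z_\ell)\in D(G_b(E),\mathbb Z_\ell).$$
The choice of an integral form of the highest weight representation defining $T_\mu$ affects only finitely many $\ell$.

**Theorem 4.5.** *Assume that all blocks occurring in $\rho\otimes\mathbb C$ belong to $\mathfrak B_G$.*

1. *There is a compact $C\in D(G_b(E),\mathbb C)$ with the following property. Let $C_\Lambda$ be a compact model of $C$ over a finitely generated $\mathbb Z[1/p]$-algebra $\Lambda\subset\mathbb C$. Then for almost all $\ell$ there are a homomorphism $\Lambda\to\overline{\mathbb Z}_\ell$ and an isomorphism*
$$C_\Lambda\otimes^{\mathbb L}_\Lambda\overline{\mathbb Z}_\ell\simeq C_\ell\otimes_{\mathbb Z_\ell}\overline{\mathbb Z}_\ell .$$
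2. *For almost all $\ell$, the cohomology of $C_\ell$ is torsion-free.*

*Proof.* The $C_\ell$ are the realizations of the compact object
$$C_{\rm mot}=i_b^*T_\mu i_{b'!}\rho\in D(G_b(E),\mathbb Z[1/N])\otimes D_{\rm mot}(k).$$
Put $C=\nu(C_{\rm mot})$. Suppose that (1) fails for some model $C_\Lambda$. Choose a non-principal ultrafilter $\mathcal U$ containing the infinite set of exceptional primes, and apply Proposition 2.1 to its realization $r$.

After base change to $\mathcal K_\Gamma$, the object $C_{\rm mot}$ is a finite sum of compact objects $(T_\mu\rho')_{\mathfrak s}$, with $\rho'\in D(\mathfrak s')$ and $\mathfrak s'\in\mathfrak B_G$. At the point $0$, the sheaf $\rho'\otimes\chi_{\mathfrak s'}$ lies in $\mathcal E_G$, which is Hecke-stable. By Proposition 4.4, the fibre of $(T_\mu\rho')_{\mathfrak s}$ at $0$ is zero or is isotypic for the character $\chi_{\mathfrak s}\chi_{\mathfrak s'}^{-1}$. Apply Lemma 2.2 and take the fibre at $x$. We obtain
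$$r(C_{\rm mot})\simeq C\otimes_{\mathbb C}\mathcal O=C_\Lambda\otimes^{\mathbb L}_\Lambda\mathcal O .$$

As $\Lambda$ is finitely presented, the map $\Lambda\to\mathcal O$ is induced by homomorphisms $\Lambda\to\overline{\mathbb Z}_\ell$, for $\ell$ in a member of $\mathcal U$. Consider the natural functor on compact objects
$$D(G_b(E),\mathcal O)^\omega=D(G_b(E),\mathbb Z[1/p])^\omega\otimes\mathrm{Perf}(\mathcal O)\longrightarrow\prod\nolimits_{\mathcal U}D(G_b(E),\overline{\mathbb Z}_\ell)^\omega .$$
It sends the two sides of the isomorphism to $(C_\ell\otimes\overline{\mathbb Z}_\ell)_\ell$ and $(C_\Lambda\otimes^{\mathbb L}\overline{\mathbb Z}_\ell)_\ell$. So these complexes are isomorphic for all $\ell$ in a member of $\mathcal U$. This contradicts the choice of $\mathcal U$ and proves (1).

For (2), choose a model $C_\Lambda$. Smooth representations over $\mathbb Z[1/p]$ decompose by depth [Dat, Appendix A], and the depth of the $C_\ell$ is bounded because $C_{\rm mot}$ is compact. So there is a pro-$p$ congruence subgroup $K_0\subset G_b(E)$, independent of $\ell$, such that every nonzero subrepresentation of every $H^i(C_\ell)$ has $K_0$-fixed vectors. It suffices to show that $H^i(C_\ell)^{K_0}$ is torsion-free.

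The Hecke algebra of $K_0$ is finitely generated over $\mathbb Z[1/p]$, by the Cartan and Iwahori decompositions. Over $\mathbb C$ it is a finite module over a finitely generated central subalgebra [Ber]. After enlarging $\Lambda$, the same is therefore true over $\Lambda$. Thus the groups $H^i(C_\Lambda^{K_0})$, almost all of which vanish, are finite modules over a finitely generated commutative $\Lambda$-algebra. By generic freeness we may assume that they are free over $\Lambda$. Then $H^i(C_\Lambda^{K_0}\otimes^{\mathbb L}\overline{\mathbb Z}_\ell)$ is free for every homomorphism $\Lambda\to\overline{\mathbb Z}_\ell$, and (2) follows from (1). ∎

It remains to decide when $\mathfrak B_G$ contains every block. Fix one prime $\ell$, and consider the following property of a quasi-split group $M$, with $\overline{\mathbb Q}_\ell$-coefficients.

$(*)$ *If $\pi$ is a supercuspidal representation of $M(E)$ whose parameter is not elliptic, then some $i_1^*T_Vi_{1!}\pi$ has a non-supercuspidal constituent.*

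This is a variant of the conjecture of [HHS] and Takaya that cuspidal sheaves have elliptic parameters. Hansen and Mann [HM] also use [HKW] to prove statements of this kind.

**Proposition 4.6.** *If every Levi subgroup of $G$ satisfies $(*)$, then $\mathfrak B_G$ contains every block. Groups of classical type satisfy $(*)$.*

*Proof.* Take $r$ to be the $\ell$-adic realization. By induction and Lemma 3.2(1), every block outside $\mathfrak B_G$ is basic and supercuspidal. Let $\mathcal E^\perp$ be the category of sheaves that pair to zero with $\mathcal E_G$. By Proposition 4.4 and (4), it consists of the sheaves with no component in $\mathfrak B_G$. By the duality (1), it is Hecke-stable.

Suppose $\mathcal E^\perp\ne0$. The identity is a summand of $T_{V^\vee}T_V$ for $V\neq 0$, so a Hecke operator moves a nonzero object of $\mathcal E^\perp$ to a nonzero object on the neutral component. We thus find a supercuspidal $\pi$ of $G(E)$ lying in $\mathcal E^\perp$. Its parameter is not elliptic. Over $\mathcal K_\Gamma$, the non-supercuspidal components of $i_1^*T_Vi_{1!}\pi$ are compact and vanish at $0$. By Lemma 2.2 they vanish at $x$. This contradicts $(*)$ and proves the first assertion.

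Let $G'\to G$ induce an isomorphism of adjoint groups. Pullback to $\mathrm{Bun}_{G'}$ intertwines $T_V$, for $V\in\mathrm{Rep}(\hat G')$, with the operator of $V|_{\hat G}$, and it is compatible with parameters [FS, §IX.6]. It preserves supercuspidality. So $(*)$ for $G'$ implies $(*)$ for $G$. By the same reference, $(*)$ passes to products and Weil restrictions. For $\mathrm{SL}_n$ it is vacuous, since all supercuspidals have elliptic parameters [FS, Theorems IX.6.1 and IX.7.4].

Let $G$ be $\mathrm U_n$, $\mathrm{SO}_n$ or $\mathrm{GSp}_4$. For even orthogonal groups, everything below is understood up to the outer automorphism. By [DHKZ, Theorem II], the Fargues–Scholze parameter is the semisimplification of the classical one. So if $\pi$ is as in $(*)$, the discrete parameter $\varphi$ of $\pi^\vee$ is non-trivial on $\mathrm{SL}_2$. Its packet then contains a non-supercuspidal discrete series $\pi'$ [Mœ, GT].

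Let $\tau,\tau'$ be the representations of $S_\varphi$ attached to $\pi^\vee,\pi'$. Choose $\mu$ so that the highest weight representation $V_\mu$ has a constituent in common with $\tau'^\vee\otimes\tau$. Then $Z(\hat G)^{W_E}$ acts trivially on $V_\mu$, so $1\in B(G,\mu)$. By [HKW, Theorem 1.0.2] (see [Pe] for even orthogonal groups), the virtual representation $\mathrm{Mant}_{1,\mu}(\pi^\vee)$ agrees on elliptic elements with a sum of members of the packet in which $\pi'$ occurs. Discrete series characters are linearly independent on the elliptic set, so $\mathrm{Mant}_{1,\mu}(\pi^\vee)$ is not a combination of supercuspidals. Its contragredient is the class of $i_1^*T_Vi_{1!}\pi$, for $V=V_\mu$ or its dual. This proves $(*)$. ∎

We now deduce Theorem 1.2.

**Theorem 4.7.** *If $K$ contains the pro-$p$ radical of an Iwahori subgroup, or if $G$ is of classical type, then $H^*_c(\mathrm{Sht}(G,b,\mu)_{K,\mathbb C_p},\mathcal S_\mu)$ is torsion-free for almost all $\ell$.*

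*Proof.* Take $b'=1$ and $\rho=\text{c-Ind}_K^{G(E)}\mathbb Z[1/N]$, where $N$ is divisible by all primes dividing the pro-order of $K$. By [FS, §IX.3], the cohomology in question is that of $C_\ell$, up to a shift, a twist by a character, and replacing $\mu$ by its dominant inverse.

In the first case, every irreducible representation with $K$-fixed vectors belongs to the principal series. Parameters of tori are elliptic, so all blocks of $\rho\otimes\mathbb C$ have elliptic support and lie in $\mathfrak B_G$. In the second case they lie in $\mathfrak B_G$ by Proposition 4.6. Theorem 4.5(2) applies in both cases. ∎

## 5. Applications

We first prove Theorem 1.3.

**Theorem 5.1.** *For $g\geq 1$ and $N\ge3$ prime to $p$, the supersingular locus $S\subset\mathcal A_{g,N}\otimes\overline{\mathbb F}_p$ has torsion-free $\mathbb Z_\ell$-cohomology for almost all $\ell$.*

*Proof.* Take $G=\mathrm{GSp}_{2g}$ over $\mathbb Q_p$, with $\mu$ the Siegel cocharacter, $b$ basic and $K$ hyperspecial. Let $\mathcal M=\mathrm{Sht}(G,b,\mu)_{K,\mathbb C_p}$. As in the previous proof, Theorem 4.5 applies to $C_\ell=R\Gamma_c(\mathcal M,\mathbb Z_\ell)$, up to a shift.

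By [RZ, Theorem 6.30], the tube of $S$ is a finite disjoint union of quotients $\Delta_j\backslash\mathcal M$, where the $\Delta_j\subset G_b(\mathbb Q_p)$ are discrete, torsion-free and cocompact. Since $\mathcal A_{g,N}$ is smooth over $\mathbb Z_p$, the tube has the same cohomology as $S$. Poincaré duality gives, as in [Fa, §4.5],
$$R\Gamma(S,\mathbb Z_\ell)\simeq\bigoplus_jR\mathrm{Hom}_{\mathbb Z_\ell}\big(C_\ell\otimes^{\mathbb L}_{\mathbb Z_\ell[\Delta_j]}\mathbb Z_\ell,\ \mathbb Z_\ell\big)[-2\dim\mathcal M].$$

Choose a model $C_\Lambda$ as in Theorem 4.5. For a compact open $K_0\subset G_b(\mathbb Q_p)$, the module $\text{c-Ind}_{K_0}^{G_b(\mathbb Q_p)}\Lambda$ is finite free over $\Lambda[\Delta_j]$. So each $C_\Lambda\otimes^{\mathbb L}_{\Lambda[\Delta_j]}\Lambda$ is a perfect complex of $\Lambda$-modules. After localizing $\Lambda$, these finitely many complexes have free cohomology. By Theorem 4.5(1), for almost all $\ell$ the complexes $C_\ell\otimes^{\mathbb L}_{\mathbb Z_\ell[\Delta_j]}\mathbb Z_\ell$ are then sums of shifts of finite free modules. So are their duals. ∎

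For groups not of classical type, Theorem 4.5 also gives information at arbitrary depth.

**Corollary 5.2.** *Suppose that $G$ is tamely ramified and that $p$ does not divide the order of its absolute Weyl group. Let $e$ be an idempotent in the rational Hecke algebra of $K$. Assume that every irreducible complex representation $\pi$ with $e\pi\ne0$ has non-singular supercuspidal support. Then $e\,H^*_c(\mathrm{Sht}(G,b,\mu)_{K,\mathbb C_p},\mathcal S_\mu)$ is torsion-free for almost all $\ell$.*

*Proof.* The idempotent is defined over some $\mathbb Z[1/N]$. By [CF, Theorem 1.1.1(3)], non-singular supercuspidals have elliptic Fargues–Scholze parameters. Apply Theorem 4.5(2) to the summand of $\text{c-Ind}_K^{G(E)}\mathbb Z[1/N]$ cut out by $e$. ∎
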